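\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm,a4paper]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle#1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Spacetime bounds for defocusing NLKG]{Global spacetime bounds for defocusing Klein--Gordon equations at and below the mass-critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global, translation invariant spacetime bound, polynomial in the energy, for the defocusing Klein--Gordon equation with any power $1<p<1+\frac4d$ in any dimension. Consequently every finite energy solution decays. No smallness, symmetry or spatial decay is assumed. At the mass-critical power in two dimensions, we bound the scattering norm explicitly by $\exp(E^C)$, for real or vector-valued solutions. Both results rest on a substitute for the interaction Morawetz inequality: the stress-energy tensor has an almost convex potential, and concentration of the solution forces this potential to be strictly convex.
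\end{abstract}
\maketitle

\section{Introduction}

We study the large time behaviour of the defocusing nonlinear Klein--Gordon equation (NLKG)
\begin{equation}\label{KG}
\partial_t^2u-\Delta u+u+|u|^{p-1}u=0,\qquad (u,u_t)(0)\in H^1\times L^2,
\end{equation}
where $u:\R\times\R^d\to\R^n$ and $1<p\le1+\frac4d$. Real and complex solutions correspond to $n=1$ and $n=2$. Solutions are global and conserve the energy
\[
E(u)=\int_{\R^d}\tfrac12\big(|u_t|^2+|\nabla u|^2+|u|^2\big)+\tfrac1{p+1}|u|^{p+1}\,dx.
\]

Between the mass-critical power $1+\frac4d$ and the energy-critical power, scattering in the energy space is due to Brenner \cite{Br}, Ginibre--Velo \cite{GV2} and Nakanishi \cite{N1}. For real solutions, the endpoint $p=1+\frac4d$ was reached by Killip--Stovall--Visan \cite{KSV} for $d=2$, by Ikeda--Inui--Okamoto \cite{IIO} for $d=1$, and by Cheng--Guo--Masaki \cite{CGM} for $d\ge3$. These three papers use concentration compactness together with Dodson's theorems \cite{D} on the mass-critical nonlinear Schr\"odinger equation (NLS). They leave two questions. What happens to large solutions below the mass-critical power? How large can the scattering norm be at that power?

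For NLS, the interaction Morawetz inequality \cite{CKSTT,CGT,PV} gives a global spacetime bound for every defocusing power, and Visciglia \cite{Vi} deduced that $H^1$ solutions decay in the whole energy-subcritical range. The inequality depends on the conservation of mass, which \eqref{KG} lacks. The classical Morawetz estimates for \eqref{KG} \cite{Mo,N1} carry a decaying weight, and they allow a solution to concentrate infinitely often along a sparse sequence of times. Our first theorem excludes this.

\begin{theorem}\label{thA}
Let $d\ge1$, $1<p<1+\frac4d$ and $2<r<\frac{2d}{d-2}$ ($2<r<\infty$ if $d\le2$). There are finite $q$ and $C$, depending only on $d,p,r,n$, such that for $E\ge2$ every solution of \eqref{KG} with $E(u)\le E$ satisfies
\[
\|u\|_{L^q_tL^r_x(\R\times\R^d)}\le E^C,\qquad \lim_{t\to\pm\infty}\|u(t)\|_{L^r}=0.
\]
In particular the potential energy tends to zero.
\end{theorem}

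The theorem includes the long-range powers $p\le1+\frac2d$, for which scattering fails; see \cite{Gl}. Our second theorem answers the second question in the plane.

\begin{theorem}\label{thB}
Let $d=2$ and $p=3$. There is $C=C(n)$ such that for $E\ge2$ every solution of \eqref{KG} with $E(u)\le E$ scatters in $H^1\times L^2$ and satisfies
\[
\int_\R\int_{\R^2}|u|^4\,dx\,dt\le\exp(E^C).
\]
\end{theorem}

To our knowledge, the literature contains no global unweighted bound for large solutions of \eqref{KG} below the mass-critical power, and no explicit bound at that power. We do not prove scattering for $1+\frac2d<p<1+\frac4d$, and we obtain an explicit scattering bound only for $d=2$.

We now describe the proofs. First, we count the times at which a solution concentrates (Theorem \ref{thC}). After integration in $d-1$ space variables, the stress-energy tensor is given by the Hessian of a Lipschitz function $\Phi$ on $\R^{1+1}$. For a positive tensor $\Phi$ would be convex, an observation which underlies Serre's compensated integrability \cite{Se}. Our tensor is not positive, but $\Phi$ is convex up to an error $O(D^{1/2})$ on sets of diameter $D$. We show that concentration creates more convexity than this error can remove. Distant concentration points therefore have separated slopes, and there is room for only boundedly many of them. A different interaction estimate built on the energy density was used by Dodson \cite{Dw} for the energy-critical wave equation.

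Second, in the planar cubic case, the solution between two concentrations splits into pieces which nearly solve an NLS system. This link with NLS is the one used in \cite{N2,KSV,CGM}. The time intervals are too long for the exact Schr\"odinger flow to be a good approximation, so we estimate the perturbed system directly (Theorem \ref{thD}). The tool is the bilinear virial identity of Planchon and Vega \cite{PV}, localized in frequency in the spirit of \cite{D,IT}. In particular we use neither Dodson's theorem nor the recent proof of its planar case by Wang \cite{W}.

\section{Preliminary}

\subsection{Notation}
Constants $C,c>0$ and implicit constants depend only on the fixed exponents and on $d,n$. They may change from line to line. Always $E(u)\le E$ and $E\ge2$. For $d=2$ we put $S_I(f)=\int_I\int|f|^4\,dx\,dt$. Fix a real radial $\varphi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and set
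\[
f_{\xi,r}=\varphi\big((D-\xi)/r\big)f,\qquad P_{\le r}f=f_{0,r},\qquad D=-i\nabla.
\]
A \emph{symbol at scale $r$} is a function of several frequencies, each confined to a ball of radius $O(r)$, whose derivatives of order $k$ are $O(r^{-k})$. The associated multilinear operator is an average of products of translates, against a kernel dominated by a fixed $L^1$-normalized bump. Hence estimates for products which are uniform in the translations extend to such operators. We use this without further comment.

\subsection{Well-posedness theory}
Finite energy solutions of \eqref{KG} are global and unique, propagate at speed at most one, and satisfy the local conservation laws for energy and momentum in the sense of distributions; see \cite{GV1}. For $d=2$ we have the standard estimates (see \cite[Section 2]{KSV})
\begin{equation}\label{disp}
\|e^{it\jb\nabla}P_{\le N}f\|_\infty\les N^2|t|^{-1}\|f\|_1\quad(N\ge1),\qquad
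\|\jb\nabla^{-1}e^{it\jb\nabla}f\|_4\les|t|^{-1/2}\|f\|_{4/3}.
\end{equation}
If $iv_t=\jb\nabla v+\jb\nabla^{-1}F$, then $\|v\|_{L^4_{t,x}}\les\|v(t_0)\|_{H^{1/2}}+\|F\|_{L^{4/3}_{t,x}}$. For $p=3$, the function $v=u+i\jb\nabla^{-1}u_t$ solves this equation with $F=|u|^2u$, $u=\Re v$. The usual consequences are as follows. If $\|v(t_0)\|_{H^{1/2}}$ is small, then $\|u\|_{L^4_{t,x}}\les\|v(t_0)\|_{H^{1/2}}$. If $S_\R(u)<\infty$, then $u$ scatters. Finally, splitting $I$ into intervals with small $S$ and using energy conservation,
\begin{equation}\label{pers}
S_I(\jb\nabla^{1/2}v)\les E^2(1+S_I(u)).
\end{equation}

\subsection{Refined Strichartz estimates}
Let $d=2$ and $\Gamma\ge2$, and let $N_0$ be a large absolute constant. Let $\mathcal B$ be a ball of radius between $1$ and $\Gamma$. Let $\omega$ be a real phase with $\nabla^2\omega\ge\Gamma^{-1}$ and $|\partial^\alpha\omega|\le\Gamma$ on $2\mathcal B$ for $2\le|\alpha|\le N_0$. Write $Lf=e^{-it\omega(D)}f$, where $\hat f$ is supported in $\mathcal B$. There are $\theta>0$ and $q_1\in(\frac{10}3,4)$ such that
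\begin{gather}
\|Lf\|_{L^4_{t,x}}\le\Gamma^C\|f\|_2^{1-\theta}\Big(\sup_\tau|\tau|^{-1/2}\|\hat f\|_{L^1(\tau)}\Big)^\theta,\label{MVV}\\
\|Lf\|_{L^{q_1}_{t,x}}\le\Gamma^Cs^{2-4/q_1}\|\hat f\|_\infty\quad\text{if $\hat f$ is supported in a square of side $s$}.\label{rest}
\end{gather}
The supremum is over squares. Estimate \eqref{MVV} is due to Moyua, Vargas and Vega \cite{MVV}, and \eqref{rest} is a rescaled restriction theorem; see \cite{TVV}. These results concern normalized elliptic phases. Cutting $\mathcal B$ into $\Gamma^C$ pieces and making affine changes of variables reduces our case to that one. We also need the bilinear estimate of \cite{Bo}, which follows from Plancherel and Cauchy--Schwarz: if $\hat f$ is supported in $B(\xi,s)$ and $\hat g$ outside $B(\xi,Ks)$, with $K\ge2$, then
\begin{equation}\label{bil}
\big\||Lf||Lg|\big\|_{L^2_{t,x}}\le\Gamma^CK^{-1/2}\|f\|_2\|g\|_2.
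\end{equation}

Call $\psi$ a \emph{$\Gamma$-wave} on $I$ if it has Fourier support in $\mathcal B$ and $F=(i\partial_t-\omega(D))\psi$ satisfies $\|\psi\|_{L^\infty_tL^2_x}+\|F\|_{L^{4/3}_{t,x}}\le\Gamma$. Cut $I$ into $k$ intervals with equal shares of $\iint|F|^{4/3}$, and on each replace $\psi$ by the free wave with the same initial value. By the Strichartz estimate,
\begin{equation}\label{step}
\text{this changes $\psi$ by at most $\Gamma^Ck^{-1/2}$ in $L^4_{t,x}$.}
\end{equation}

\begin{lemma}\label{inv}
Let $\psi,\psi'$ be $\Gamma$-waves on $I$, and let $\Xi$ contain the Fourier support of $\psi'$. Then
\[
\big\||\psi||\psi'|\big\|_{L^2_{t,x}}\le\Gamma^C\beta^c,\qquad
\beta=\sup_{\xi\in\Xi,\ r>0}r^{-1/5}\|\psi_{\xi,r}\|_{L^5(I\times\R^2)}.
\]
\end{lemma}

\begin{proof}
Fix $0<\gamma<1$. We extract packets as in \cite{Bo}. If $\|f\|_2\le1$ and $\|Lf\|_4\ge\gamma$, then \eqref{MVV} gives a square $\tau$ of side $s$ with $\int_\tau|\hat f|\ge\gamma's$, where $\gamma'=(\gamma/\Gamma)^C$. The restriction of $\hat f$ to $\tau\cap\{|\hat f|\le2/(\gamma's)\}$ has $L^2$ norm at least $\gamma'/2$. Remove it and repeat. Together with \eqref{step}, this writes $\psi'$, up to an error $\gamma$ in $L^4$, as a sum of $(\Gamma/\gamma)^C$ free waves $h$ restricted to time intervals. Each $h$ has $L^2$ norm at most $\Gamma$ and Fourier support in some $B(\xi,2s)$ with $\xi\in\Xi$. By \eqref{rest}, $\|h\|_{q_1}\le(\Gamma/\gamma)^Cs^{1-4/q_1}$.

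By \eqref{bil} and \eqref{step} with $k\sim K^{1/2}$, we have $\||h||\psi-\psi_{\xi,Ks}|\|_2\le\Gamma^CK^{-1/4}$. The exponent $q_2$ given by $\frac1{q_1}+\frac1{q_2}=\frac12$ lies in $(4,5)$. H\"older's inequality and interpolation between $L^4$ and $L^5$ give $\||h||\psi_{\xi,Ks}|\|_2\le(K\Gamma/\gamma)^C\beta^c$, the powers of $s$ cancelling. Thus
\[
\big\||\psi||\psi'|\big\|_2\le\Gamma^C\gamma+(\Gamma/\gamma)^C\big(K^{-1/4}+K^C\beta^c\big).
\]
Optimize in $K$ and then in $\gamma$.
\end{proof}

\section{Proof of the main theorems}

We state the two main ingredients, which are proved in Sections \ref{s4} and \ref{s5}, and deduce Theorems \ref{thA} and \ref{thB} from them.

\begin{theorem}[Number of concentrations]\label{thC}
Let $d\ge1$, $1<p\le1+\frac4d$, $\rho\ge1$ and $0<\kappa\le1$. For a sufficiently large $C$, put
\[
R=\rho\,(E/\kappa)^C\ \text{ if }p<1+\tfrac4d,\qquad R=\rho\exp\big((E/\kappa)^C\big)\ \text{ if }p=1+\tfrac4d.
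\]
Then $\{t:\sup_x\int_{B(x,\rho)}|u(t)|^2>\kappa\}$ is covered by $O(R^2)$ intervals of length $R^2$.
\end{theorem}

Let $G\ge0$ be a fixed polynomial on $\C^n$ of bidegree $(2,2)$ in $(\psi,\bar\psi)$, and let $N=\partial_{\bar\psi}G$. We will take $G=\frac1{16}(2|\psi|^4+|\psi\cdot\psi|^2)$. Then $N(\psi)$ is the part of $|\Re\psi|^2\Re\psi$ of bidegree $(2,1)$.

\begin{theorem}[Low-frequency model]\label{thD}
There is $C_0$ with the following property. Let $M\ge2$ and $\e\le\exp(-M^{C_0})$. Let $\omega$ be real, with $|\partial^\alpha(\nabla^2\omega-2\,\mathrm{Id})|\le\e$ on $\R^2$ for $|\alpha|\le N_0$. Suppose that $\psi\in C(I;L^2(\R^2;\C^n))$ has Fourier support in $B(0,1)$ and
\[
i\psi_t=\omega(D)\psi+N(\psi)+e,\qquad\|\psi\|^2_{L^\infty_tL^2_x}\le M,\qquad\|e\|_{L^{4/3}_{t,x}}\le\e.
\]
Then $S_I(\psi)\le\exp(M^{C_0})$.
\end{theorem}

\subsection{Proof of Theorem \ref{thA}}
Summing the Gagliardo--Nirenberg inequality over unit balls gives
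\[
\|f\|_{2+4/d}^{2+4/d}\les\sup_x\|f\|_{L^2(B(x,1))}^{4/d}\|f\|_{H^1}^2.
\]
By interpolation, if $\|u(t)\|_r\ge\lambda$ with $\lambda\le1$, then $\int_B|u(t)|^2>(\lambda/E)^C$ for some unit ball $B$. By Theorem \ref{thC}, the set of such $t$ is bounded and has measure at most $(E/\lambda)^C$. Since also $\|u(t)\|_r\les E^{1/2}$, both assertions follow. \qed

\subsection{Reduction to small amplitude}
For the rest of this section $d=2$ and $p=3$. We write $\Lambda$ for any quantity of the form $\exp(E^C)$, and $a(t)=\|u(t)\|_4$.

\begin{proposition}\label{amp}
For $0<\e_0<1$, the set $\{t:a(t)>\e_0\}$ is covered by $\Lambda\e_0^{-C}$ unit intervals.
\end{proposition}

\begin{proof}
\textbf{Step 1. Sublinear growth.} Let $\kappa=E^{-C}$ and $\rho\ge1$. Call $J_k=[k\rho,(k+1)\rho]$ \emph{good} if $\int_B|u(t)|^2\le\kappa$ for all $t\in J_k$ and all balls $B$ of radius $10\rho$. By Theorem \ref{thC}, all but $\Lambda\rho^4$ of the $J_k$ are good.

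Let $J_k$ be good, and let $\chi$ be a cutoff to a ball of radius $10\rho$, equal to $1$ on the concentric ball of radius $5\rho$. For $t\in J_k$ and $h\le\frac12$, Taylor's formula and \eqref{KG} give $\|\chi u_t(t)\|_{H^{-1}}\les\kappa^{1/2}h^{-1}+hE^{3/2}$. By interpolation, $\chi(u,u_t)(t)$ is small in $H^{1/2}\times H^{-1/2}$. Apply the small data theory and finite speed of propagation, and sum over a boundedly overlapping family of balls. This gives $S_{J_k}(u)\les E^2$. On the other intervals we use $a^4\le4E$. Taking $\rho=|J|^{1/6}$, we conclude that
\begin{equation}\label{sub}
S_J(u)\le\Lambda|J|^{5/6}\quad\text{for every interval $J$ with }|J|\ge1.
\end{equation}

\textbf{Step 2. The distant past.} For $t_1\ge0$ let
\[
u_1(t)=\int_0^{t_1}\jb\nabla^{-1}\sin((t-s)\jb\nabla)\,|u|^2u(s)\,ds.
\]
This is a difference of two free waves of energy at most $E$. Let $\ell=t-t_1\ge1$. By \eqref{disp}, \eqref{sub} and $\|u\|_3^3\le\|u\|_2a^2$,
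\[
\|P_{\le N}u_1(t)\|_\infty\les N^2E^{1/2}\int_0^{t_1}\frac{a(s)^2}{t-s}\,ds\le\Lambda N^2\ell^{-1/12}.
\]
Therefore $\|u_1(t)\|_4\le\Lambda(N\ell^{-1/24}+N^{-1/2})$, and optimizing gives $\|u_1(t)\|_4\le\Lambda\ell^{-1/72}$.

\textbf{Step 3. The recent past.} Let $a_0(t)$ be the $L^4_x$ norm of the free wave with the data of $u$. It is $O(E^{1/2})$ in $L^4_t\cap L^\infty_t$. Hence, for all but $\Lambda\rho^{100}$ values of $k\ge1$, both $J_{k-1}$ and $J_k$ are good and $\|a_0\|_{L^{100}(J_{k-1}\cup J_k)}\le\rho^{-1}$. For such $k$, choose $[t_1,t_2]\subset J_{k-1}$ of length $\rho^{1/2}$ with $S_{[t_1,t_2]}(u)\les E^2\rho^{-1/2}$. For $t\ge t_2$, Step 2 and \eqref{disp} give
\[
a(t)\le a_0(t)+\Lambda(t-t_1)^{-1/72}+C\int_{t_1}^t(t-s)^{-1/2}a(s)^3\,ds.
\]
By fractional integration, an interval $J$ contributes $O(\|a\|_{L^4(J)}^2\|a\|_{L^{100}(J)})$ to the $L^{100}$ norm of the integral. So the first two terms, and the contribution of $[t_1,t_2]$, are at most $\Lambda\rho^{-c}$ in $L^{100}(t_2,(k+1)\rho)$. Split this interval into $O(E^2)$ pieces on which $\|a\|_{L^4}$ is small. Induction over the pieces gives $\|a\|_{L^{100}(J_k)}\le\Lambda\rho^{-c}$.

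Since $|a(t)-a(s)|\les E^{1/2}|t-s|^{1/2}$, we get $a\le\Lambda\rho^{-c}$ on $J_k$. Take $\rho=\Lambda\e_0^{-C}$, and treat negative times in the same way.
\end{proof}

\subsection{Intervals of small amplitude}
Since $a^4\le4E$, Theorem \ref{thB} follows from Proposition \ref{amp} and the next result.

\begin{proposition}
There is $\e_0=\exp(-E^C)$ such that $S_I(u)\le\Lambda$ whenever $a\le\e_0$ on $I+[-1,1]$.
\end{proposition}

\begin{proof}
Let $J=\exp(E^{C_1})$ with $C_1$ large. By continuity we may assume that $I$ is compact and $S_I(u)\le J$, and prove $S_I(u)\le J/2$. Choose
\[
J\ll\Gamma_1\ll\sigma^{-1}\ll\Gamma\ll\gamma^{-1}\ll\e_0^{-1},
\]
each comparable to a large fixed power of the previous one, with $\gamma^{-1}$ an integer. Norms are taken on $I\times\R^2$.

\textbf{Step 1. Normal form.} Let $V=P_{\le\Gamma}v$. By \eqref{pers}, $\|v-V\|_4\le J^C\Gamma^{-1/2}$. Hence $V$ solves the equation for $v$ up to an error $J^C\Gamma^{-1/2}$ in $L^{4/3}$. Interpolating in time between $P_{\le\Gamma}u$ and $P_{\le\Gamma}u_{tt}$ gives $\|V\|_\infty\le\Gamma^C\e_0^{1/2}$.

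The terms of $|\Re V|^2\Re V$ other than $N(V)$ have phases $\pm\jb{\xi_1}\pm\jb{\xi_2}\pm\jb{\xi_3}-\jb\xi$, where $\xi$ is the output frequency and the number of plus signs is $0$, $1$ or $3$. These phases have size $\ges\Gamma^{-1}$, because $\sum_{i=1}^3\jb{\eta_i}\ge(9+|\sum\eta_i|^2)^{1/2}$. As in \cite{Sh}, we remove these terms by adding to $V$ cubic expressions whose kernels have $L^1$ norm at most $\Gamma^C$. The new errors contain two extra factors of $V$, which we put in $L^\infty$. We obtain $\tilde V$, with Fourier support in $B(0,6\Gamma)$, such that
\begin{gather*}
i\tilde V_t=\jb\nabla\tilde V+\jb\nabla^{-1}N(\tilde V)+O_{L^{4/3}}(J^C\Gamma^{-1/2}),\\
\|\tilde V-V\|_{L^4\cap L^\infty_tL^2_x}+\|\tilde V\|_5\le\Gamma^C\e_0^c.
\end{gather*}

\textbf{Step 2. Decoupling.} Take a grid of frequency squares $Q$ of side $\sigma$, and subdivide them into cells of side $\gamma\sigma$. Sharp projections $\Pi$ to squares are uniformly bounded on $L^{4/3}$, $L^4$ and $L^5$. Let $\tilde V^\flat$ be the part of $\tilde V$ within distance $10\gamma\sigma$ of the grid lines. This projection has norm at most $\Gamma^C$ on $L^4$.

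By \eqref{step}, we can approximate $\tilde V$ in $L^4$, to any fixed negative power of $\Gamma$, by a piecewise free wave with $\Gamma^C$ pieces. On average over translations of the grid, each of their initial values has mass $O(\gamma E)$ within that distance of the grid lines. So the grid can be chosen with $\|\tilde V^\flat\|_4\le\Gamma^{-1}$.

By Lemma \ref{inv}, the product of the projections of $\tilde V$ to two cells which do not touch has $L^2$ norm at most $(\Gamma/\gamma)^C\e_0^c$. This stays negligible after summation over all cells. Three mutually touching cells of $\tilde V-\tilde V^\flat$ lie in a single $Q$, and so does their output under $N$. Therefore $\psi_Q=\Pi_Q\tilde V$ satisfies $\|\Pi_QN(\tilde V)-N(\psi_Q)\|_{4/3}\le J^C\Gamma^{-1}$. If $\xi_Q$ is the centre of $Q$, then
\[
i\partial_t\psi_Q=\jb\nabla\psi_Q+\jb{\xi_Q}^{-1}N(\psi_Q)+e_Q,\qquad\|e_Q\|_{4/3}\les\sigma\|\psi_Q\|_4^3+J^C\Gamma^{-1/2}.
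\]
Use \eqref{pers} to discard the frequencies outside a square of side $\sim\Gamma_1$, and expand the fourth power of the rest. The same product estimate gives
\begin{equation}\label{dec}
S_I(u)\les1+\sum_{|\xi_Q|\le\Gamma_1}S_I(\psi_Q).
\end{equation}

\textbf{Step 3. Rescaling.} Fix $Q$ as in \eqref{dec}. Let $\mathsf v$ and $H$ be the gradient and Hessian of $\jb\xi$ at $\xi_Q$, and let $B=(H/2)^{-1/2}$. Then $B\ge\sqrt2$ and $\det B=2\jb{\xi_Q}^2$. Define $\Psi$ by
\[
\psi_Q(t,x)=\sigma\jb{\xi_Q}^{1/2}e^{ix\cdot\xi_Q-it\jb{\xi_Q}}\,\Psi\big(\sigma^2t,\sigma B(x-\mathsf vt)\big).
\]
Then $S(\Psi)=2S_I(\psi_Q)$ and $\|\Psi\|_{L^2_x}^2=2\jb{\xi_Q}\|\psi_Q\|_{L^2_x}^2$. Moreover $\Psi$ has Fourier support in $B(0,1)$ and solves the equation of Theorem \ref{thD}, with error $O(\jb{\xi_Q}\|e_Q\|_{4/3})$ and
\[
\omega(\eta)=\sigma^{-2}\big(\jb{\xi_Q+\sigma B\eta}-\jb{\xi_Q}-\sigma\mathsf v\cdot B\eta\big).
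\]
After cutting off $\omega-|\eta|^2$ outside the unit ball, the hypotheses hold with $M=CE$ and $\e\le\sigma\Gamma_1^C$. Thus $S_I(\psi_Q)\le\exp((CE)^{C_0})$.

The initial masses $M_Q$ of the functions $\Psi$ have sum $O(E)$. So all but $O(E)$ of them are below any fixed small constant. For those, the Strichartz estimate and a continuity argument give $\|\psi_Q\|_4\les M_Q^{1/2}+\Gamma_1^C\Gamma^{-1/2}$. Now \eqref{dec} yields $S_I(u)\les E\exp((CE)^{C_0})$, which is at most $J/2$ if $C_1$ is large.
\end{proof}

\section{Counting concentrations: proof of Theorem \ref{thC}}\label{s4}

\subsection{An almost convex potential}
Write $u_j=\partial_ju$, $\Box=\partial_t^2-\Delta$, $m=|u|^2$ and $g=\frac{p-1}{2(p+1)}|u|^{p+1}$. By \eqref{KG},
\begin{gather}
|u_t|^2-|\nabla u|^2=m+|u|^{p+1}+\tfrac12\Box m,\label{shell}\\
\ell:=\tfrac12\big(|u_t|^2-|\nabla u|^2-m\big)-\tfrac1{p+1}|u|^{p+1}=g+\tfrac14\Box m.\label{ell}
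\end{gather}
The stress-energy tensor is the symmetric matrix $T$ with entries
\[
T_{00}=e=|u_t|^2-\ell,\qquad T_{0j}=P_j=-u_t\cdot u_j,\qquad T_{jk}=u_j\cdot u_k+\delta_{jk}\ell.
\]
It is divergence free in $(t,x)$, and $|T|\les e$. For $\mathbf n=(n_0,n')\in\R^{1+d}$,
\begin{equation}\label{Tnn}
T(\mathbf n,\mathbf n)=|n'\cdot\nabla u-n_0u_t|^2+(|n'|^2-n_0^2)\big(g+\tfrac14\Box m\big).
\end{equation}
If $|n'|\ge|n_0|$, only the term with $\Box m$ can be negative. If $|n'|\le|n_0|$, the whole expression is nonnegative. Indeed, let $\mathbf n=(-\beta,\alpha\mathbf e_j)$ with $|\alpha|\le|\beta|$, let $\pm$ be the sign of $\alpha\beta$, and let $\nabla'$ omit $\partial_j$. Then
\begin{equation}\label{DE}
\begin{split}
T(\mathbf n,\mathbf n)={}&|\alpha\beta||u_j\pm u_t|^2+\tfrac12(|\beta|-|\alpha|)^2(|u_t|^2+|u_j|^2)\\
&+(\beta^2-\alpha^2)\big(\tfrac12|\nabla'u|^2+\tfrac12m+\tfrac1{p+1}|u|^{p+1}\big).
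\end{split}
\end{equation}

By the conservation laws, for each $j$ there is a function $\Phi^j(t,y)$ on $\R^2$ with
\[
\partial_y\Phi^j=\int_{x_j<y}e\,dx,\qquad\partial_t\Phi^j=-\int_{x_j<y}P_j\,dx.
\]
It satisfies $|\nabla\Phi^j|\le2E$ and, in the sense of distributions,
\begin{equation}\label{Hess}
(\alpha\partial_t+\beta\partial_y)^2\Phi^j=\int_{x_j=y}T(\mathbf n,\mathbf n)\,dx',\qquad\mathbf n=(-\beta,\alpha\mathbf e_j).
\end{equation}

\begin{lemma}\label{conv}
On any disc of radius $D\ge1$, the function $\Phi^j$ is within $O(ED^{1/2})$ of a convex function.
\end{lemma}

\begin{proof}
Mollify $\Phi^j$ at scale $r$ with a nonnegative kernel. This changes it by $O(Er)$. By \eqref{Tnn}--\eqref{Hess}, after moving $\Box$ onto the kernel, the Hessian of the result is at least $-CEr^{-3}$. A quadratic polynomial of size $O(Er^{-3}D^2)$ on the disc restores convexity. Take $r=D^{1/2}$.
\end{proof}

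\subsection{Concentration forces strict convexity}
Let $\tau=R^2$, and let $A$ be a large constant, to be fixed in Section \ref{count}. The constant in the definition of $R$, and the implicit constants in the next proof, may depend on $A$.

\begin{proposition}\label{strict}
If $\int_{B(x_0,\rho)}|u(t_0)|^2\ge\kappa$, then there is $j$ such that, with $X=(t_0,x_{0,j})$,
\[
\Phi^j(X+Z)+\Phi^j(X-Z)-2\Phi^j(X)\ge AER\qquad\text{for all }|Z|=\tau.
\]
\end{proposition}

\begin{proof}
Take $(t_0,x_0)=0$. Suppose that for each $j$ the inequality fails for some $Z=\tau z$, where $z=(\alpha,\beta)$ is a unit vector depending on $j$.

\textbf{Step 1. The stress in a tube is bounded.} By the Lipschitz bound, the second difference with step $Z$ is at most $CER$ at every $X\in B(0,20R)$. Integrate it against $R^{-3}\phi(X/R)$, where $0\le\phi\in C_c^\infty(B(0,20))$ equals $1$ on $B(0,10)$. By \eqref{Hess},
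\[
\iint W(t,x_j)\,T(\mathbf n,\mathbf n)\,dx\,dt\le CE,\qquad
W(X)=R^{-3}\int_{-\tau}^\tau(\tau-|s|)\,\phi\Big(\frac{X-sz}R\Big)ds.
\]
We have $W\ges1$ within distance $5R$ of the segment $\{sz:|s|\le\tau/2\}$. Also $|\nabla^2W|\les R^{-2}$ and $W$ is supported in $|t|\les R^2$, so $|\iint W\Box m|\les E$.

If $|\beta|\ge2|\alpha|$, then $T(\mathbf n,\mathbf n)\ges e$ by \eqref{DE}. By finite speed of propagation, $B(0,2R)$ contains energy at least $\kappa/2$ for $|t|\le R$. This gives $\kappa R\les E$, which is false. Hence $v_j=\beta/\alpha$ lies in $[-2,2]$. Put $v=(v_1,\dots,v_d)$. Using \eqref{Tnn} if $|v_j|\le1$ and \eqref{DE} otherwise, we obtain
\begin{equation}\label{tube}
\int_0^{\tau/5}\int_{|x-vt|\le2R}|\nabla u+v\otimes u_t|^2+\sum_j|1-v_j^2|\,|u|^{p+1}\,dx\,dt\les E.
\end{equation}

\textbf{Step 2. The concentration spreads at most like $t^{1/2}$.} Let $\delta=c(\kappa/E)^2$ and $r_0=\rho(E/\kappa)^C$. Let $r_0\le r\le R$ and $h=\delta r^2$. For a fixed $\chi\in C_c^\infty(B(0,2))$, write $\chi_r=\chi((x-vt)/r)$. For an interval $J\subset[0,h]$, integration by parts, boundary terms included, gives
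\begin{equation}\label{box}
\Big|\int_J\int\chi_r\,\Box m\,dx\,dt\Big|\les E.
\end{equation}
Let $\chi\ge0$ and $\mathbf T=\int_J\int\chi_rT$. By \eqref{Tnn}, \eqref{DE} and \eqref{box}, the matrix $\mathbf T+CE\,\mathrm{Id}$ is nonnegative. For $\mathbf n_j=(-v_j,\mathbf e_j)$, \eqref{Tnn}, \eqref{tube} and \eqref{box} give $|\mathbf T(\mathbf n_j,\mathbf n_j)|\les E$. Since $|\mathbf T|\les Eh$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{flux}
|\mathbf T(\mathbf n_j,\mathbf n)|\les Eh^{1/2}|\mathbf n|\qquad\text{for all }\mathbf n.
\end{equation}
By taking differences, \eqref{flux} also holds when $\chi$ changes sign.

Now fix $\chi\ge0$ equal to $1$ on $B(0,1)$. Write $v=|v|\theta$ with $|\theta|=1$, and take $\mathbf n=(1,-\theta)$. The conservation laws give
\[
\frac d{dt}\int\chi_r\,(e-\theta\cdot P)\,dx=\frac1r\sum_j\int(\partial_j\chi)_r\,T(\mathbf n_j,\mathbf n)\,dx.
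\]
By \eqref{flux}, the integral on the left varies by $O(E\delta^{1/2})$ on $[0,h]$. It starts at a value at least $\kappa/2$, because $e-\theta\cdot P\ge m/2$. So it stays above $\kappa/4$.

\textbf{Step 3. Slow spreading costs potential energy.} Let $\overline F=\frac2h\int_{h/2}^h\int\chi_rF\,dx\,dt$. We write $\approx$ for equality up to $O(Eh^{-1/2})$, an error much smaller than $\kappa$. By \eqref{tube} and \eqref{box},
\[
\overline P\approx v\,\overline{|u_t|^2},\qquad
\overline{|\nabla u|^2}\approx|v|^2\,\overline{|u_t|^2},\qquad
\overline e\approx\overline{|u_t|^2}-\overline g.
\]
Step 2 therefore gives $(1-|v|)\overline{|u_t|^2}\ge\kappa/5$. In particular $1-|v|\ges\kappa/E$, and \eqref{tube} becomes
\begin{equation}\label{pot}
\int_0^{\tau/5}\int_{|x-vt|\le2R}|u|^{p+1}\,dx\,dt\les E^2/\kappa.
\end{equation}
Thus $\overline{|u|^{p+1}}\ll\kappa$, and \eqref{shell} gives $\overline m\ges\kappa$. By H\"older's inequality,
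\[
\int_{h/2}^h\int_{|x-vt|\le2r}|u|^{p+1}\,dx\,dt\ges\delta\,\kappa^{\frac{p+1}2}\,r^{2-\frac{d(p-1)}2}.
\]
The intervals $[h/2,h]$ for distinct dyadic $r$ are disjoint. Summing and using \eqref{pot}, we find
\[
\sum_{r_0\le r\le R,\ r\text{ dyadic}}r^{2-\frac{d(p-1)}2}\le(E/\kappa)^C.
\]
The exponent of $r$ is positive for $p<1+\frac4d$ and zero for $p=1+\frac4d$. In both cases this contradicts the choice of $R$.
\end{proof}

\subsection{Counting slopes}\label{count}
Let $j$ and $X$ be as in Proposition \ref{strict}. We claim that there is $s\in\R^2$ with
\begin{equation}\label{slope}
\Phi^j(X+Z)-\Phi^j(X)\ge s\cdot Z+ER^{-1}|Z|\qquad\text{for all }|Z|\ge3\tau.
\end{equation}

Let $\Psi$ be the convex approximation to $\Phi^j(X+\cdot)$ on $B(0,4\tau)$ from Lemma \ref{conv}. Subtract an affine function so that $\Psi\ge0=\Psi(0)$. If $A$ is large, then $\Psi(Z)+\Psi(-Z)\ge AER/2$ for $\tau\le|Z|\le3\tau$. Suppose that $0=\sum_{i=1}^3\lambda_iZ_i$ is a convex combination with $|Z_i|=3\tau$, labelled so that $\lambda_1\ge\frac13$. Then
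\[
\sum_i\lambda_i\Psi(Z_i)\ge\Psi(\lambda_1Z_1)+\Psi(-\lambda_1Z_1)\ge AER/2.
\]
So the convex envelope of the values of $\Psi$ on the circle $|Z|=3\tau$ is at least $AER/2$ at the origin. A supporting plane of that envelope gives $s$ such that
\[
H(Z):=\Phi^j(X+Z)-\Phi^j(X)-s\cdot Z\ge AER/3\qquad\text{for }|Z|=3\tau.
\]
For a unit vector $z$ and $3\tau\le D\le D'\le2D$, Lemma \ref{conv} gives
\[
H(D'z)/D'\ge H(Dz)/D-CED^{-1/2}.
\]
The losses over $D=3\tau2^k$, $k\ge0$, add up to $O(E/R)$. This proves \eqref{slope} for large $A$.

Clearly \eqref{slope} forces $|s|\le2E$. If $X$ and $X'$ have the same $j$ and $|X-X'|\ge3\tau$, adding their inequalities \eqref{slope} gives $|s-s'|\ge2E/R$. A disc of radius $2E$ contains only $O(R^2)$ points with this separation. Hence every $3\tau$-separated set of concentration times has $O(R^2)$ elements. Theorem \ref{thC} follows. \qed

\section{Low-frequency model: proof of Theorem \ref{thD}}\label{s5}

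We may assume that $I$ is compact. By continuity it suffices to assume $S_I(\psi)\le J=\exp(M^{C_1})$ and prove $S_I(\psi)\le\exp(M^C)$ with $C$ independent of $C_1$. We use a threshold $\kappa=M^{-C}$. The letter $\nu$ denotes any quantity $O((J/\kappa)^C\e^c)$. The constant $C_0$ is chosen last, so $\nu$ is smaller than any power of $\kappa$ which occurs. All frequency scales below are $O(1)$.

For a symbol $a(\xi,\eta)$, let $D_a(f,g)$ be the bilinear density with this symbol, normalized by $D_1(f,g)=f\cdot\bar g$. Put
\[
\Sigma_a=D_a(N(\psi),\psi)-D_a(\psi,N(\psi)),\qquad
\|F\|_*=\sup_y\Big|\int\frac{x-y}{|x-y|}F(x)\,dx\Big|.
\]
The nonlinearity contributes $-i\Sigma_a$ to $\partial_tD_a(\psi,\psi)$. Note that $|\int F|\le\|F\|_*\le\|F\|_1$. By Hardy's inequality, multiplication by $x/|x|$ is bounded on $\dot H^{1/2}(\R^2)$, so
\begin{equation}\label{hardy}
\|b'\,\nabla b\|_*\les\|b\|_{\dot H^{1/2}}\|b'\|_{\dot H^{1/2}}.
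\end{equation}

Let $\mathcal A(\xi,r)$ consist of the symbols supported in $B(\xi,4r)^2$ with $|\partial^\alpha a|\le r^{-|\alpha|}$ for $|\alpha|\le20$. For an interval $W\subset I$ define the \emph{activity}
\[
K(\xi,r;W)=\int_W\Big(\sup_{a\in\mathcal A(\xi,r)}\|\Sigma_a\|_*+r^{-1}\|\psi_{\xi,r}\|_{L^5_x}^5\Big)dt.
\]
It is additive in $W$, and
\begin{equation}\label{dbl}
K(\xi',r';W)\les(r/r')^{20}K(\xi,r;W)\qquad\text{if }B(\xi',4r')\subset B(\xi,r).
\end{equation}
Call $W$ \emph{$\sigma$-quiet} if $K(\xi,r;W)\le\kappa$ for all $\xi$ and all $\sigma\le r\le10$. We will lower $\sigma$ dyadically, subdividing intervals to keep them quiet. The point is that no subdivision is needed at a scale where the frequency distribution has a gap.

\subsection{Bilinear virial estimates}
Fix $W$ and a centre $\xi_0$ with $|\xi_0|\le2$. A Galilean transformation, which preserves the activity, lets us assume $\xi_0=0$, $\omega(0)=0$ and $\nabla\omega(0)=0$. Write $w_r=P_{\le r}\psi$ and $z_r=w_r-w_{r/2}$. Thus $z_r=0$ for $r\ge6$. Define
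\begin{gather*}
U(x,y)=(\nabla\omega(D)f)(x)\otimes\overline{g(y)}-f(x)\otimes\overline{(\nabla\omega(D)g)(y)},\\
Q_0(f,g)=\int_W\iint\frac{|(x-y)^\perp\cdot U(x,y)|^2}{|x-y|^3}\,dx\,dy\,dt,\\
Q(f,g)=\sup_hQ_0(f,g(\cdot+h)),\qquad[f,g]=\sup_h\|f\otimes\bar g(\cdot+h)\|^2_{L^2(W;\dot H^{1/2})}.
\end{gather*}
Both $Q^{1/2}$ and $[\,\cdot,\cdot\,]^{1/2}$ are translation invariant seminorms in each argument. Let $V(\xi,\eta)=\int_0^1\nabla\omega(\eta+\theta(\xi-\eta))\,d\theta$, and put $\rho_f=|f|^2$ and $j_f=D_V(f,f)$.

\begin{lemma}\label{vir}
Let $f,g$ have Fourier support in $B(0,Cr)$ and $L^4_{t,x}$ norms $O(J)$.
\begin{enumerate}
\item[(a)] $[f,g]\les Q(f,g)+r\nu$.
\item[(b)] If $\hat f$ is supported in $B(0,2s)$ and $\hat g$ in $\{r/2\le|\xi|\le2r\}$, with $s\le r/16$, then
\[
\sup_h\|f\otimes\bar g(\cdot+h)\|^2_{L^2_{t,x}}\les sr^{-2}Q(f,g).
\]
\item[(c)] The increment over $W$ of
\[
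\mathcal M(t)=\iint\frac{x-y}{|x-y|}\cdot\big(j_f(x)\rho_g(y)-\rho_f(x)j_g(y)\big)\,dx\,dy
\]
equals $Q_0(f,g)+O(r\nu)$ plus source terms. These are obtained by replacing one density $D_a(f,f)$ by $-iD_a(F,f)+iD_a(f,F)$, where $F=(i\partial_t-\omega(D))f$, or doing the same for $g$, and integrating over $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\nabla^2|x|=\frac12\int_{S^1}\theta\otimes\theta\,\delta(\theta\cdot x)\,d\theta$. On each line $\theta\cdot x=\text{const}$, each component of $\theta\cdot U(x,y)$ is a kernel of rank at most two. Its trace is thus bounded by $\sqrt2$ times its Hilbert--Schmidt norm. By Plancherel's theorem for the Radon transform,
\[
Q_0(f,g)\ges\big\||\nabla|^{-3/2}\operatorname{div}(U(x,x))\big\|^2_{L^2_{t,x}}.
\]
The symbol of $U(x,x)$ is $\nabla\omega(\xi)-\nabla\omega(\eta)=(2+\e\mu)(\xi-\eta)$, where $\mu$ is a matrix symbol at scale $r$. The first term gives the $\dot H^{1/2}$ norm. The second contributes $O(\e^2r\|f\|_4^2\|g\|_4^2)$.

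(b) On the Fourier supports, $|\nabla\omega(\xi)-\nabla\omega(\eta)|\sim r$. Inverting this multiplier writes $f(x)\otimes\bar g(y)$ as $r^{-1}$ times an average of translates of $U$. The kernel is dominated by a rapidly decaying bump at scale $1/s$ in $x$ and $1/r$ in $y$. So the left side is bounded by
\[
Cr^{-2}\sup_{h_0}s^2\int_W\iint_{|x-y-h_0|\le1/s}|U|^2\,dx\,dy\,dt.
\]
On a ball of radius $1/s$, the sum of two suitable translates of $\nabla^2|x|$ is at least $cs\,\mathrm{Id}$. This gives (b).

(c) Without sources, $\partial_t\rho_f+\operatorname{div}j_f=0$ and $\partial_tj_f+\operatorname{div}D_{V\otimes V}(f,f)=0$. Give $f,\bar f,g,\bar g$ the frequencies $\xi_1,\xi_2,\eta_1,\eta_2$, with $k=\xi_1-\xi_2=\eta_2-\eta_1$. Let $\gamma(\theta)=\nabla\omega(\xi_2+\theta k)-\nabla\omega(\eta_1+\theta k)$. The linear part of $\mathcal M'$ and the integrand of $Q_0$ are quadrilinear forms with the respective multipliers
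\[
c|k|^{-3}\Big(\int_0^1k\cdot\gamma(\theta)\,d\theta\Big)^2\quad\text{and}\quad c|k|^{-3}\big(k\cdot\gamma(0)\big)\big(k\cdot\gamma(1)\big),
\]
with the same $c$. Since $\gamma'=O(\e)k$, their difference is a sum of terms $\e r\,k^\alpha|k|^{-3}$, $|\alpha|=3$, times symbols at scale $r$. Such terms contribute $O(\e r\|f\|_4^2\|g\|_4^2)$.
\end{proof}

Let $f=\phi(D)\psi$ be $w_s$ or $z_s$. With $a=\phi(\xi)\phi(\eta)$, put
\[
m(f)=\sup_W\|f\|_2^2,\qquad\mathcal E(f)=\int_W\big(\|\Sigma_a\|_*+\|\Sigma_{aV/s}\|_*\big)\,dt\les K(0,s;W).
\]
The mass of $f$ varies on $W$ by at most $\mathcal E(f)+\nu$. For two such functions at scales at most $r$, Lemma \ref{vir}(c) gives
\begin{equation}\label{Q1}
r^{-1}Q(f,g)\les m(f)m(g)+m(f)\mathcal E(g)+m(g)\mathcal E(f)+\nu.
\end{equation}

For $f=g=w_r$ we can use the defocusing sign. Let
\[
d_r=P_{\le r}N(\psi)-N(w_r),\qquad q_r=r^{-1}[w_r,w_r],
\]
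and let $\mathcal D_r$ be the sum of $\int_W\|D_a(d_r,w_r)-D_a(w_r,d_r)\|_*\,dt$ over $a=1$, $V/r$ and $\omega(\eta)/r^2$. The source $N(w_r)$ does not change $\rho_{w_r}$. If $V$ is replaced by $\xi+\eta$, at the cost of an error $r\nu$, it contributes $-2\nabla G(w_r)$ to $\partial_tj_{w_r}$. Since $G\ge0$ and $\Delta|x|\ge0$, this adds a nonnegative term to $\mathcal M'$. Therefore
\begin{equation}\label{Q2}
q_r\les M^{3/2}r^{-1}\sup_W\|\nabla w_r\|_2+M\mathcal D_r+\nu.
\end{equation}

\subsection{Estimates of the sources}
Fix a large dyadic constant $L$, and let $\lambda=\kappa^{1/80}$. With $s$ running over dyadic multiples of $r$, define
\[
Y_r=r^{-1}Q(w_r,z_r),\qquad Z_r=r^{-1}[w_r,z_r],\qquad
\mathcal R_r=\sum_{s\ge r/L}\Big(\frac rs\Big)^{1/2}\big(\lambda Y_s+\lambda^{-1}Z_s\big).
\]

\begin{lemma}\label{src}
We have
\begin{gather}
K(0,r;W)\les Mq_{Lr}+\mathcal R_r,\qquad\mathcal E(z_r)\les\mathcal R_r,\label{s1}\\
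\mathcal D_r+\frac1{Mr^2}\int_W|\langle d_r,N(w_r)\rangle|\,dt\les\mathcal R_r+(\mathcal R_rq_{Lr})^{1/2}.\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1. High inputs.} Write $N(\psi)-N(w_{Lr})=\sum_{s>Lr}(N(w_s)-N(w_{s/2}))$. In the $s$-th term, the largest of the inputs $\xi_1,\xi_2,\xi_3$ lies between $s/2$ and $2s$ in size. The output $\xi_1-\xi_2+\xi_3$ is $O(r)$. So $|\xi_1|$ or $|\xi_3|$ is at least $s/5$. After a smooth partition at scale $s$, we may assume that $|\xi_1|\sim s$ and $|\xi_3-\xi_2|\sim s$.

Pair the first input with the fourth factor of the density, which has frequency $O(r)$. By Lemma \ref{vir}(b), this pair has squared $L^2_{t,x}$ norm $\les(r/s)\sum_{s'\sim s}Y_{s'}$. The other pair has output frequency $\sim s$ and contains a factor of frequency $\sim s$. Its squared norm is $\les\sum_{s'\sim s}Z_{s'}$. So the high inputs contribute $O(\mathcal R_r)$ in $L^1_{t,x}$ to each quartic density. For $\langle d_r,N(w_r)\rangle$ we use in addition $\|w_r\|_\infty^2\les Mr^2$.

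\textbf{Step 2. Cancellation.} We may now replace $\psi$ by $w_{Lr}$. Each quartic density has a tensor-valued symbol $\mu(\xi_1,\dots,\xi_4)$ at scale $r$, where the even factors are conjugated. Symmetrize it in the odd factors and in the even factors. Since $N(\zeta)\cdot\bar\zeta$ is real, the density vanishes on every plane wave $e^{ix\cdot\xi}\zeta$, $\zeta\in\C^n$. So $\mu$ vanishes on the diagonal, and
\[
r\mu=(\xi_1-\xi_2)\cdot\mu_1+(\xi_3-\xi_2)\cdot\mu_2+(\xi_1-\xi_4)\cdot\mu_3
\]
with symbols $\mu_i$ at scale $r$. Thus the density is an average of terms $r^{-1}b'\nabla b$, where each of $b,b'$ is a product of a translated odd factor and a translated even factor. By \eqref{hardy} it contributes $O(q_{Lr})$. Also $\|w\|_5^5\le\|w\|_2\||w|^2\|_4^2$ and $\dot H^{1/2}\subset L^4$. This proves the first part of \eqref{s1}.

\textbf{Step 3. Proof of \eqref{s2}.} The defect $d_r$ vanishes when all its inputs have size at most $r/3$. After inserting cutoffs, one of $b,b'$ therefore contains a factor of frequency $\sim r$. Its squared $L^2_t\dot H^{1/2}$ norm is $O(r\mathcal R_r)$, which gives the bound for $\mathcal D_r$. In the sextic term, group the factors into three pairs, one of which contains that factor. Estimate this pair and one other in $L^2_tL^4_x$. The third has $L^\infty_tL^2_x$ norm $O(Mr)$.

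\textbf{Step 4. The bound for $\mathcal E(z_r)$.} Here at least two of the four frequencies have size at least $r/6$. Split smoothly into the region where all frequencies have size at least $r/100$, and regions where a specified one has size at most $r/50$. In the first region, Step 2 applies, and both $b$ and $b'$ contain a factor of frequency $\sim r$.

In the other regions, partition further so that two specified frequencies have size at least $r/12$. The symbol requires that the output of $N$ and the fourth factor both lie in the annulus of $z_r$. If a factor of size $\ge r/12$ has parity opposite to the small one, pair those two, chosen so that the remaining pair also contains a factor of size $\ge r/12$. The first pair has output frequency $\sim r$, so it is $r^{-1}\nabla$ of an average of pairs of the same kind. Then \eqref{hardy} gives $O(\mathcal R_r)$.

It remains to treat the case where both large factors have the parity of a small one. This cannot occur, as there are only two factors of each parity. The proof is complete.
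\end{proof}

\subsection{A frequency gap suppresses the activity}

\begin{proposition}\label{gap}
For each $k\in\mathbb N$, the following holds if $\kappa\le M^{-C(k)}$. Let $\sigma\le L^{-2}$ and $0<\delta\le\kappa$, and let $W$ be $\sigma$-quiet. Suppose that for some $t_0\in W$ and $|\xi_0|\le2$,
\[
\int_{\delta\sigma\le|\xi-\xi_0|\le\sigma/\delta}|\hat\psi(t_0,\xi)|^2\,d\xi\le\delta.
\]
Then $K(\xi_0,\sigma;W)\les_kM^C(\kappa^k+\delta^{1/20}+\nu)$.
\end{proposition}

\begin{proof}
Take $\xi_0=0$, and let implicit constants depend on $k$. Put $k'=640k$, $r_*=L^{-k'-1}\sigma$ and $X_r=m(z_r)+\mathcal E(z_r)$. By \eqref{dbl}, $K(0,r;W)\les\kappa\max(1,\sigma/r)^{20}$. For $r\ge r_*$, estimate \eqref{Q1} and Lemma \ref{vir}(a) give
\[
X_r\les M,\qquad q_r\les M^2,\qquad Y_r+Z_r\les MX_r+\nu.
\]

\textbf{Step 1. The gap is nearly inactive.} Let $r_*\le r\le\sigma/(2\delta)$, and let $A\sim\kappa^{-1/40}$ be dyadic. For $r/A<s\le r$, the hypothesis and the bound on the mass variation give $X_s\les\delta+\kappa A^{20}+\nu\les\kappa^{1/2}$. Decompose $w_r=w_{r/A}+\sum_{r/A<s\le r}z_s$. Apply Lemma \ref{vir}(b) to the first term, and Lemma \ref{vir}(a) with \eqref{Q1} to the others. We obtain
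\[
Z_r\les A^{-1}Y_r+(\log A)^2\kappa^{1/2}X_r+\nu\les M\lambda^2X_r+\nu.
\]
So $\lambda Y_r+\lambda^{-1}Z_r\les M\lambda X_r+\nu$ in this range. For larger $r$ the left side is $O(M^2/\lambda)$. Define
\[
X^{(i)}=\sup_{r\ge L^ir_*}\min(1,\sigma/r)^{1/4}X_r.
\]
By \eqref{s1}, $X_r\les\delta+\mathcal R_r+\nu$ for $r_*\le r\le\sigma/(2\delta)$. For larger $r$ we use $X_r\les M$. Hence
\[
X^{(i+1)}\les M^2\delta^{1/5}+\nu+M\lambda X^{(i)}.
\]
We may assume $M\lambda\le\kappa^{1/160}$. After $k'$ iterations,
\[
\mathcal R_\sigma+\mathcal R_{L\sigma}\les\Delta:=M^2(\delta^{1/5}+\kappa^{4k})+\nu.
\]

\textbf{Step 2. The inner part has little energy.} Let $r=L\sigma$ and
\[
\mathcal H=\langle\omega(D)w_r,w_r\rangle+\int G(w_r)\,dx\ges\|\nabla w_r\|_2^2.
\]
By the hypothesis and the Gagliardo--Nirenberg inequality, $\mathcal H(t_0)\les M^2\delta r^2$. Moreover
\[
|\mathcal H'|=2\big|\Im\langle d_r+P_{\le r}e,\ \omega(D)w_r+N(w_r)\rangle\big|.
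\]
By \eqref{s2}, $\sup_W\|\nabla w_r\|_2^2\les M^C\Delta^{1/2}r^2$. Now \eqref{Q2} and \eqref{s2} give $q_r\les M^C\Delta^{1/4}$, and \eqref{s1} completes the proof.
\end{proof}

\subsection{Descent through the scales}
By Proposition \ref{gap}, we can choose $\delta_1=\kappa^C$ so that a gap with parameter $\delta_1$ implies $K\le\kappa^2$. We can then choose $\delta_2=\delta_1^C$ so that a gap with parameter $\delta_2$ implies $K\le\delta_1^{21}\kappa^2$. The exponents are absolute, so $\kappa=M^{-C}$ may be fixed afterwards.

\textbf{Step 1. The initial partition.} If $r$ is a large constant, then $w_r=\psi$, $d_r=0$ and $\mathcal R_r=0$. So \eqref{Q2} and \eqref{s1} give $K(0,r;I)\le M^C$. Let $\sigma_0=\delta_1/(64L^2)$. By additivity and \eqref{dbl}, $I$ splits into $M^C$ intervals which are $\sigma_0$-quiet.

\textbf{Step 2. Passing from $\sigma$ to $\sigma/2$.} Let $W$ be $\sigma$-quiet, with $\sigma\le\sigma_0$. By \eqref{dbl}, a subinterval $W'$ is $\sigma/2$-quiet provided that
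\begin{equation}\label{goal}
K(\xi,8\sigma;W')\le\kappa^2\qquad\text{for all }\xi\in\sigma\mathbb Z^2.
\end{equation}
Only centres with $|\xi|\le2$ matter. Fix $t_0\in W$, and call $\xi$ \emph{heavy} if $\hat\psi(t_0)$ has mass greater than $\delta_1$ in $B(\xi,8\sigma/\delta_1)$. If $\xi$ is not heavy, Proposition \ref{gap} gives \eqref{goal} on all of $W$. There are $O(M\delta_1^{-3})$ heavy lattice points, and each has $K(\xi,8\sigma;W)\le\kappa$. So we can always achieve \eqref{goal} by splitting $W$ into $M^C$ intervals.

Now put $r=64\sigma/\delta_1$ and
\[
h_\sigma(t)=\iint_{\delta_2r\le|\xi-\eta|\le r/\delta_2}|\hat\psi(t,\xi)|^2|\hat\psi(t,\eta)|^2\,d\xi\,d\eta.
\]
Suppose that $h_\sigma(t_0)\le\delta_1\delta_2$ for some $t_0\in W$, and let $\xi$ be heavy at this time. By averaging, there is $\xi_0\in B(\xi,8\sigma/\delta_1)\cap B(0,1)$ such that the annulus $\delta_2r\le|\eta-\xi_0|\le r/\delta_2$ has mass at most $\delta_2$. By Proposition \ref{gap} at scale $r$ and \eqref{dbl},
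\[
K(\xi,8\sigma;W)\les\delta_1^{-20}K(\xi_0,r;W)\le\delta_1\kappa^2.
\]
In this case \eqref{goal} holds on $W$, and we do not split it.

\textbf{Step 3. The number of intervals.} Continue Step 2 until $\sigma^2|I|M^{5/2}\le\kappa$. Take a final interval and a time $t$ in it. If its ancestor at scale $\sigma$ was split, then $h_\sigma(t)>\delta_1\delta_2$. On the other hand,
\[
\sum_{\sigma\in\sigma_02^{\mathbb Z}}h_\sigma(t)\les M^2\log(1/\delta_2).
\]
So at most $M^C$ of its ancestors were split, each into at most $M^C$ pieces. There are therefore at most $\exp(M^C)$ final intervals.

\textbf{Step 4. Conclusion.} On a final interval $W$ we have $r^{-1}\|\psi_{\xi,r}\|^5_{L^5(W\times\R^2)}\les\kappa$ for all $|\xi|\le1$ and $r>0$. This follows from quietness down to the last scale, and from Bernstein's inequality below it. If $S_W(\psi)>1$, pass to a subinterval on which $S(\psi)=1$. There $\psi$ is a $CM$-wave, and Lemma \ref{inv} with $\psi'=\psi$ gives $1\le M^C\kappa^c$. This is false for our choice of $\kappa$. Hence $S_W(\psi)\le1$ on every final interval, and $S_I(\psi)\le\exp(M^C)$. This proves Theorem \ref{thD}. \qed

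\end{document}
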